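\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\turn}{\mathsf{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Singularities with Dense Trajectories]{On Non-Collision Singularities with Dense Trajectories in the Spatial $N$-Body Problem}
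\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a non-collision singularity of the Newtonian $N$-body problem the size of the system tends to infinity in finite time. For four bodies the motion is then known to approach a line. We prove that for every $N\ge 7$, with $N-1$ equal masses and one small mass, there is a collision-free solution on a bounded time interval along which the trajectory of \emph{every} body is dense in $\R^3$. In particular, no body tends to infinity. For $N\ge 6$ the limiting shapes formed by the heavy clusters can fill an open set. The proof combines the shadowing of chains of close encounters, averaging, and a controllability argument.
\end{abstract}
\maketitle

\section{Introduction}

A solution of the $N$-body problem can cease to exist at a finite time $T$ in two ways. At a collision every body has a limiting position, and each colliding cluster approaches the set of central configurations \cite{SaariBook}. This rigidity makes a local theory possible. It underlies McGehee's blow-up of the triple collision \cite{McGehee}, and the theorem of Duignan and Dullin \cite{DD} that simultaneous binary collisions in the planar 4-body problem are precisely $C^{8/3}$-regularisable. At a \emph{non-collision singularity} the configuration has no limit. The least mutual distance still tends to zero \cite{Painleve}, but the moment of inertia tends to infinity \cite{vonZeipel}. These singularities are the remaining obstacle to global existence for almost every initial condition, the first of Simon's problems \cite{Simon}. This paper asks how much asymptotic structure they must have.

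Mather and McGehee \cite{MM} found collinear solutions that become unbounded in finite time after infinitely many binary collisions. Collision-free examples are due to Xia \cite{Xia} for five bodies, to Gerver \cite{Gerver91} for many bodies in the plane, and to Xue \cite{Xue} and Gerver, Huang and Xue \cite{GHX} for four. In each of these the bodies leave along a line or along an expanding regular polygon. Saari \cite{Saari77} proved that four bodies must approach a line, and used this to show that their singularities have measure zero. Asymptotic directions also play a central role in the recent extension of his result by Quaschner \cite{Quaschner}.

Our main result, Theorem~\ref{thm:dense}, shows that the situation is entirely different for more bodies. For every $N\ge7$ and masses $1,\dots,1,\mu$ with $\mu$ small, there is a collision-free solution on a bounded interval $[0,T)$ such that
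\[
\overline{q_k([0,T))}=\R^3\qquad\text{for every } k=1,\dots,N.
\]
The system goes to infinity, but none of its bodies does. Theorem~\ref{thm:shapes} shows that, for $N\ge 6$, the heavy clusters of a single solution can accumulate on a whole open set of shapes, which need not be central. The construction is self-contained and imposes no symmetry. It does not decide the question of measure.

The mechanism is easy to describe. A light particle bouncing rapidly between heavy ones acts like a gas. It pushes them apart and cools as they recede. Suppose that one of the heavy particles is a tight binary. The light particle, the \emph{messenger}, can then be reheated by striking a component that moves towards it. Gerver \cite{Gerver84} proposed this as a way to inflate a triangle. Our observation is that the order of the visits and the phases of the strikes can be used as \emph{controls}. They prescribe the repulsion between each pair of heavy particles separately. When the expansion is rapid, a small imbalance between the repulsions produces any desired slow change of shape. Each heavy particle can therefore be brought to the centre of mass in turn, while the others continue outwards. Two difficulties remain. The binary must supply enough energy without losing its own shape, and a fixed point of $\R^3$ must be hit with a relative precision that tends to zero.

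The paper is organised as follows. Section~\ref{sec:coordinates} introduces coordinates near an encounter of the messenger. In Section~\ref{sec:excursion} we define an ideal system, in which encounters are instantaneous and flights are straight, and prove that true solutions follow it. Ideal systems of this kind were studied by Knauf and Quaschner \cite{KQ}. The shadowing is in the spirit of Bolotin and MacKay \cite{BM,Bolotin}, with the additional task of matching the rapidly rotating phase of the binary. In Section~\ref{sec:dense} the ideal system is averaged, the resulting control problem is solved, and the theorems are proved. Two estimates are deferred to the appendices.

\section{Coordinates Near an Encounter}\label{sec:coordinates}

\subsection{The spatial $N$-body problem}
Let $N\ge6$ and set the gravitational constant to $1$. The messenger has mass $\mu=\kappa^2$ and position $x$, and the other bodies have mass $1$. They are grouped into $K=N-2$ \emph{sites} with positions $c_i$ and velocities $V_i$. Site $1$ is a binary of mass $M_1=2$ with components at $c_1\pm y/2$. The sites $2,\dots,K$ are single bodies, so $M_i=1$. On $(\R^3)^K$ we use the mass inner product $\langle X,X'\rangle=\sum M_iX_i\cdot X_i'$, with its norm $\|\cdot\|$ and gradient $\nabla$. Put
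\[
W=\kappa\dot x,\qquad w=|W|.
\]

The unperturbed binary obeys $\ddot y=-2y/|y|^3$. Let $\cE$ be the $5$-manifold of oriented Kepler ellipses with eccentricity $0<e<1$. We replace $(y,\dot y)$ by the osculating ellipse $\eta\in\cE$ and the mean anomaly $\theta$. Differences of ellipses are taken in local coordinates. If $a$ is the semi-major axis, the energy and frequency of the binary are
\[
h=-\frac1{2a},\qquad \omega=4|h|^{3/2}.
\]
The response of the ellipse to an impulse is the linear map
\[
B(\eta,\theta)=\frac{\partial\eta}{\partial\dot y}:\R^3\to T_\eta\cE,\qquad dh(Bb)=\tfrac12\dot y\cdot b .
\]
The phase space has coordinates
\[
Q=(c_1,\dots,c_K,x,\theta),\qquad P=(V_1,\dots,V_K,\eta,W).
\]
If only the force inside the binary is retained, then $\dot P=0$ and $\dot Q=f(P):=(V,W/\kappa,\omega)$.

There are two small parameters. The first is $\kappa$. The second is $1/L$, where $L$ is the order of the distances between the sites in units in which the binary has size of order one. We always fix $\kappa$ before $L$.

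\subsection{Encounters with a single body}
The isolated encounter of the messenger with a site $i\neq1$ is a two-body problem. We describe it by the incoming velocities $V_i$, $W/\kappa$ and the outgoing direction $\nu\in S^2$ of the relative velocity. If $\nu$ is not parallel to $W-\kappa V_i$, these determine a collision-free hyperbola, which depends smoothly on them. We place its pericentre at $t=0$, with $c_i(0)=0$. The outgoing values are
\begin{equation}\label{eq:single}
W^+=W+\frac{|W-\kappa V_i|\,\nu-W+\kappa V_i}{1+\kappa^2},\qquad V_i^+=V_i-\frac{\kappa}{M_i}(W^+-W).
\end{equation}
As $\kappa\to0$ we have $W^+\to w\nu$ and, by conservation of energy,
\begin{equation}\label{eq:singlegain}
\frac{|W^+|^2-w^2}{2\kappa}\to V_i\cdot(w\nu-W).
\end{equation}

\subsection{Encounters with the binary}
For small $\kappa$ the messenger crosses the binary so quickly that only one component deflects it appreciably. We label this component by $\sigma=\pm1$.

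\begin{proposition}\label{prop:binary}
Fix $\sigma$ and a compact set of parameters $(V_1,\eta,W,\nu,\theta)$ on which $W$, $\nu$ and $y(\eta,\theta)$ are pairwise non-parallel. For small $\kappa$ there is a $C^1$ family of solutions of the isolated 3-body problem, parametrised by a neighbourhood of this set, with the following properties.
\begin{enumerate}[(i)]
\item $c_1(0)=0$ and $\eta(t)=\eta+O(\kappa)$ for all $t$. The distance from the messenger to either component is at least $c(1+|t|)$, with $c=c(\kappa)>0$.
\item $(V_1(t),\eta(t),W(t))$ tends to $(V_1,\eta,W)$ as $t\to-\infty$, and to a limit $(V_1^+,\eta^+,W^+)$ as $t\to+\infty$. The second formula of \eqref{eq:single} holds with $i=1$.
\item As $\kappa\to0$, in the $C^1$ topology, $W^+\to w\nu$ and
\begin{equation}\label{eq:gain}
\frac{\eta^+-\eta}{\kappa}\to-\sigma B(\eta,\theta)(w\nu-W),\qquad
\frac{|W^+|^2-w^2}{2\kappa}\to\Big(V_1+\frac\sigma2\dot y(\eta,\theta)\Big)\cdot(w\nu-W).
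\end{equation}
\end{enumerate}
The family is equivariant under the scaling symmetry of the 3-body problem.
\end{proposition}

The proof is given in Appendix~\ref{app:binary}. The next corollary says that the phase of the strike controls the outgoing speed.

\begin{corollary}\label{cor:diffeo}
If in addition $y\cdot(w\nu-W)\ne0$ on the compact set, then $(\nu,\theta)\mapsto W^+$ is a local diffeomorphism for small $\kappa$.
\end{corollary}

\begin{proof}
The Jacobian matrix of $(\nu,\theta)\mapsto\big(W^+/|W^+|,\,(|W^+|^2-w^2)/2\kappa\big)$ tends to a block triangular matrix. Its diagonal blocks are the identity and $-\sigma\, y\cdot(w\nu-W)/(\omega|y|^3)$.
\end{proof}

Write $\zeta=(\nu,\theta)$ for an encounter with the binary and $\zeta=\nu$ otherwise. The sign $\sigma$ is suppressed in the notation. In both cases $P^+=P^+(P,\zeta)$ denotes the outgoing value of $P$, in which the entries of the other sites are unchanged, and $P^-=P$.

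\subsection{The flow away from an encounter}
A \emph{slow state} is a pair $\bs=(X,P)$ with $X\in(\R^3)^K$. The data of an encounter with site $i$ are $\bz=(\bs,\zeta)$ if $i=1$, and $\bz=(\bs,\zeta,\Theta)$ with $\Theta\in\R$ if $i\neq1$. They determine a point $\iota_L(\bz)$ of the $N$-body phase space as follows. The messenger and site $i$ are in the state at $t=0$ of their isolated encounter, translated by $LX_i$. Every other site $k$ has position $LX_k$ and velocity $V_k$. If $i\ne1$, the binary has ellipse $\eta$ and anomaly $L\Theta$. If $i=1$, we set $\Theta=0$.

Let $(Q(t),P(t))$ be the $N$-body solution starting at $\iota_L(\bz)$, with $\theta$ lifted to $\R$. With $Q_0=(X,X_i,\Theta)$ define
\[
\Phi_L(\bz,t)=\big(Q(Lt)/L,\,P(Lt)\big),\qquad
\Phi_\infty(\bz,t)=\big(Q_0+tf(P^\pm),\,P^\pm\big)\quad\text{for }\pm t>0 .
\]
Call $(\bz,t)$ \emph{clear} if $t\neq0$ and, in the rectilinear motion $\Phi_\infty$ between times $0$ and $t$, the only meeting among the sites and the messenger is the given one at time $0$.

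\begin{lemma}\label{lem:flight}
Fix a small $\kappa$ and a compact set of clear pairs $(\bz,t)$. For large $L$ the solution is collision-free between times $0$ and $Lt$, and its positions are within $O(\log L)$ of those of the rectilinear motion. Moreover, $\Phi_L-\Phi_\infty$ is $O(L^{-1}\log L)$ in $C^0$ and tends to zero in $C^1$.
\end{lemma}

The proof is given in Appendix~\ref{app:flight}.

\section{The Excursion Map and its Shadowing}\label{sec:excursion}

\subsection{The ideal system}
Put $r_{ij}=|X_i-X_j|$ and $d_{ij}=(X_i-X_j)/r_{ij}$. In the ideal system the messenger goes from site $i$ to site $j$ as follows. The direction $\nu$ and the flight time $\tau$ are found from the \emph{aiming equation}
\begin{equation}\label{eq:aim}
W^+(P,\zeta)=\kappa V_j+\frac{\kappa}{\tau}(X_j-X_i),
\end{equation}
and the slow state becomes $(X+\tau V^+,P^+)$. If $i=1$, then $\sigma$ and $\theta$ remain at our disposal.

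The direction of $W$ changes at every encounter, but the \emph{reduced state} $\bu(\bs)=(X,V,\eta,w)$ changes slowly. A \emph{turn} $\turn$ is a triple $(k,i,j)$ of distinct sites, meaning that the messenger arrives at $i$ from $k$ and leaves for $j$. If $i=1$, the turn also carries a choice of $(\sigma,\theta)$. Otherwise we set $\sigma=0$. With $n_\turn=d_{ik}+d_{ij}$, define the vector field
\begin{equation}\label{eq:Xi}
\Xi_\turn:\quad X'=\frac{r_{ij}}{w}V,\quad V_i'=\frac{w}{M_i}n_\turn,\quad \eta'=\sigma wB(\eta,\theta)n_\turn,\quad w'=-\Big(V_i+\frac\sigma2\dot y(\eta,\theta)\Big)\cdot n_\turn ,
\end{equation}
the other velocities being constant.

\begin{definition}
The turn $\turn$ is \emph{regular} at $\bu$ if no three sites are collinear, if $3w^2>2|h|$ and, in case $i=1$, if $y(\eta,\theta)$ is neither parallel to $d_{1k}$ or $d_{1j}$ nor orthogonal to $n_\turn$. An \emph{excursion} $\chi$ is a sequence of turns
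\[
(k,1,i_1),\ (1,i_1,i_2),\ \dots,\ (i_{l-2},i_{l-1},1),\qquad i_1,\dots,i_{l-1}\ne1 .
\]
It is regular at $\bu$ if all its turns are.
\end{definition}

Let $\cR$ be a compact set of pairs $(\bu,\chi)$ with $\chi$ regular at $\bu$. In particular, only finitely many sequences of sites occur. Let $\cR_\kappa$ be the compact set of $(\bs,\chi)$ with $(\bu(\bs),\chi)\in\cR$ and $|W/w-d_{1k}|\le\sqrt\kappa$.

\begin{lemma}\label{lem:excursion}
For small $\kappa$ the following hold near $\cR_\kappa$, with uniform error terms.
\begin{enumerate}[(i)]
\item The successive aiming equations of $\chi$ have non-degenerate solutions, and the flights are clear. The final slow state $F(\bs,\chi)$ is $C^1$ in $(\bs,\theta)$, and it satisfies $W/w=d_{1i_{l-1}}+O(\kappa)$.
\item $\bu(F(\bs,\chi))=\bu+\kappa\sum_{\turn\in\chi}\Xi_\turn(\bu)+o(\kappa)$, and the total flight time $\bar\tau$ is comparable to $\kappa$.
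\item The phase advance $\vartheta=\omega(\eta^+)\bar\tau$ satisfies $\partial\vartheta/\partial\theta\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the unknowns $(\nu,\kappa/\tau)$, equation \eqref{eq:aim} converges in $C^1$ to $w\nu=(\kappa/\tau)(X_j-X_i)$. This has the non-degenerate solution $\nu=-d_{ij}$, $\tau=\kappa r_{ij}/w$. Since no three sites are collinear, the flight is clear and $\nu$ is not parallel to the incoming direction. This gives (i). As $w\nu-W=-wn_\turn+o(1)$, statement (ii) follows from \eqref{eq:single}--\eqref{eq:gain}.

For (iii), fix $\bs$ and put $w^+=|W^+|$ at the first turn. This number determines $W^+$ and the first flight time by \eqref{eq:aim}. It then determines $V_1^+$ and $h^+$ by conservation of momentum and energy, and the later flights by \eqref{eq:single}. The resulting formulas for $h^+$ and $\bar\tau/\kappa$ are smooth in $(w^+,\kappa)$ up to $\kappa=0$. There they read
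\[
h^+=h+\tfrac12\big(w^2-(w^+)^2\big),\qquad \bar\tau/\kappa=(r_{1i_1}+\dots+r_{i_{l-1}1})/w^+ .
\]
Consequently
\[
\frac{\partial\log\vartheta}{\partial w^+}=\frac{3w}{2|h|}-\frac1w+o(1)>0 .
\]
Finally, \eqref{eq:aim} confines $W^+$ to a line on which $w^+$ is a regular parameter. Hence $dw^+/d\theta\neq0$ by Corollary~\ref{cor:diffeo}.
\end{proof}

The ideal system inherits the classical integrals. With the messenger at site $i$, the quantities
\begin{equation}\label{eq:integrals}
\tfrac12\|V\|^2+\tfrac12w^2+h,\qquad \sum M_kV_k+\kappa W,\qquad \sum M_kX_k\times V_k+\kappa X_i\times W
\end{equation}
are conserved, and $\sum M_kX_k+\kappa^2X_i$ changes at a rate equal to the second of them. We denote by $\cI_\kappa$ the collection of these four quantities. Its value $\cI_0$ at $\kappa=0$ is a function of $\bu$.

\subsection{Shadowing}
Fix $\cR$ and a small $\kappa$. Let $\zeta(\bs,\chi)$ be the value of $\zeta$ at the first turn of the ideal excursion. A small number $r>0$ will be fixed in the next proof.

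\begin{definition}
An \emph{$L$-disc} at $(\bs,\chi)\in\cR_\kappa$ is an $r$-Lipschitz map $\gamma$ from the closed ball of radius $r$ about $\zeta(\bs,\chi)$ to the slow states, such that $|\gamma-\bs|\le L^{-1/2}$. Its \emph{points} are the states $\iota_L(\gamma(\zeta),\zeta)$.
\end{definition}

\begin{proposition}\label{prop:shadow}
There are $r$ and $C$ such that the following holds for all large $L$. For each $L$-disc $\gamma$ at $(\bs,\chi)$ there is a slow state $\bs'$ with
\[
|\bs'-F(\bs,\chi)|\le CL^{-1/2}
\]
and the following property. For every $\chi'$ with $(\bs',\chi')\in\cR_\kappa$ there is an $L$-disc $\gamma'$ at $(\bs',\chi')$, each point of which is reached from a point of $\gamma$ by a collision-free solution in time $L(\bar\tau+o(1))$. The initial point depends continuously on the final one. Moreover, $|\gamma'-\bs'|\le CL^{-1}\log L$, and the Lipschitz constant of $\gamma'$ tends to zero uniformly as $L\to\infty$.
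\end{proposition}

\begin{proof}
Let $\bz_0=(\bs_0,\zeta)$, $\bz_1,\dots,\bz_{l-1}$, $\bz_l=(\bs_l,\zeta')$ be data for the successive encounters, and let $L\tau_1,\dots,L\tau_l$ be the times between them. They belong to one solution if the forward and backward flows agree at the midpoint of each flight:
\begin{equation}\label{eq:match}
\Phi_L(\bz_{m-1},\tau_m/2)-\Phi_L(\bz_m,-\tau_m/2)=
\begin{cases}0,&1\le m<l,\\ \vartheta_*\,\partial_\theta,&m=l.\end{cases}
\end{equation}
Here $\vartheta_*$ may be any element of $(2\pi/L)\Z$, and we take one nearest to the ideal phase advance $\vartheta(\bs,\chi)$. Write \eqref{eq:match} as $\cF_L(\bs_0,\bx,\zeta')=0$, where
\[
\bx=(\zeta,\tau_1,\dots,\tau_l,\bz_1,\dots,\bz_{l-1},\bs_l).
\]
A slow state has $6N-4$ components, so there are $6Nl$ equations and $6Nl$ unknowns.

Replace $\Phi_L$ by $\Phi_\infty$ to obtain $\cF_\infty$. Since $P^-=P$, this map depends neither on $\zeta'$ nor on the sign of the last encounter. The equations $\cF_\infty=0$ express three things. The data form an ideal excursion from $\bs_0$; the phases are $\Theta_m=\omega(\eta^+)(\tau_1+\dots+\tau_m)$; and $\vartheta=\vartheta_*$. By Lemma~\ref{lem:excursion}(i), the first two conditions determine $\bx$ non-degenerately as a function of $(\bs_0,\theta)$. By Lemma~\ref{lem:excursion}(iii), the third determines $\theta$ non-degenerately. Hence $A=\partial_\bx\cF_\infty$ is invertible at the ideal excursion $\bx_0$ of $(\bs,\chi)$, and $A^{-1}$ is bounded over $\cR_\kappa$.

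Now substitute $\bs_0=\gamma(\zeta)$ and consider the maps
\[
\bx\mapsto\bx-A^{-1}\cF(\gamma(\zeta),\bx,\zeta'),\qquad \cF=\cF_\infty\text{ or }\cF_L,
\]
on the ball $|\bx-\bx_0|\le r$. If $r$ is small and then $L$ is large, both have Lipschitz constant at most $1/2$, by Lemma~\ref{lem:flight}. Both move $\bx_0$ by $O(L^{-1/2})$. They therefore have fixed points $\bx_\infty$ and $\bx_L(\zeta')$ within $O(L^{-1/2})$ of $\bx_0$. By Lemma~\ref{lem:flight} again, $\bx_L(\zeta')-\bx_\infty=O(L^{-1}\log L)$, and the Lipschitz constant of $\bx_L$ tends to zero. Take $\bs'$ and $\gamma'(\zeta')$ to be the $\bs_l$-components of $\bx_\infty$ and $\bx_L(\zeta')$.
\end{proof}

Note that the next excursion $\chi'$ may be chosen after $\bs'$ is known. This will prevent the accumulation of errors.

\section{Dense Trajectories}\label{sec:dense}

\subsection{Geometric Sketch of Proof}
For $\rho>0$ let $D_\rho$ multiply $X$ by $\rho$, the velocities $V$, $W$ by $\rho^2$, and the size of the ellipse $\eta$ by $\rho^{-4}$. The fields $\Xi_\turn$ and the ideal system are invariant under $D_\rho$ and under rotations. The scaling symmetry $(q,\dot q)\mapsto(\rho^4q,\rho^{-2}\dot q)$ of the $N$-body problem maps
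\begin{equation}\label{eq:rescale}
\iota_L(D_\rho\bs,\zeta)\quad\text{to}\quad\iota_{\rho^5L}(\bs,\zeta).
\end{equation}

The solution will be built in stages. At each stage the system has size $\rho$, speeds $\rho^2$ and a binary of size $\rho^{-4}$, so that $L=\rho^5$. The stage lasts a time of order $1/\rho$ and at least doubles $\rho$. Hence the total time is finite. During a stage the ideal system takes a chosen site \emph{exactly} to a chosen point. The true solution then misses this point by $O(\rho L^{-1/2})=O(\rho^{-3/2})$, which tends to zero. It remains to show that the ideal system can be steered in this way, with the rescaled state returning to a fixed compact set.

\subsection{The averaged system}
Take a finite set of turns in which every triple $(k,i,j)$ occurs. For positive numbers $\alpha_\turn$, let $\alpha_{kij}$ be their sum over the turns with the given triple, and let $\alpha_{ij}=\sum_k\alpha_{kij}$. We call $(\alpha_\turn)$ a system of \emph{weights} if
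\[
\alpha_{kij}=\alpha_{jik},\qquad \alpha_{ij}=\alpha_{ji}.
\]
The weights form an open cone in a rational linear space. The \emph{averaged system} is
\begin{equation}\label{eq:averaged}
\frac{d\bu}{d\lambda}=\sum_\turn\alpha_\turn(\lambda)\,\Xi_\turn(\bu).
\end{equation}
In terms of $\ell(X)=\sum_{i\ne j}\alpha_{ij}r_{ij}$, its first two components are
\begin{equation}\label{eq:macro}
X'=\frac{\ell}{w}V,\qquad V'=w\nabla\ell .
\end{equation}
The set $\cC=\{\cI_0=0\}$ is invariant. A solution is called \emph{regular} if all turns in use are regular along it.

A \emph{programme} is a division of a $\lambda$-interval into finitely many blocks, with a set of turns and constant rational weights on each. The phases of the turns may vary continuously within a block. Call a slow state \emph{ready} if $|W/w-d_{12}|\le\sqrt\kappa$.

\begin{lemma}\label{lem:average}
Consider a compact family of regular solutions of a programme, in which the initial state and the phases vary continuously. For small $\kappa$ there is a chain of ideal excursions, with a fixed sequence of sites and signs, that leads from any ready state over an initial state of the family to a ready state. It depends continuously on the data. Its reduced states converge uniformly to the averaged solution as $\kappa\to0$.
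\end{lemma}

\begin{proof}
On a block let $q$ be a common denominator of the weights. Form a directed multigraph whose vertices are the ordered pairs of distinct sites, with $q\alpha_\turn$ arrows from $(k,i)$ to $(i,j)$ for each turn $\turn=(k,i,j)$. The vertex $(i,j)$ has in-degree $q\alpha_{ij}$ and out-degree $q\alpha_{ji}$, and these are equal. The graph is connected because $K\ge4$. So it has an Euler circuit based at $(2,1)$, which is a sequence of excursions. By Lemma~\ref{lem:excursion}, one circuit changes $\bu$ by $q\kappa\sum\alpha_\turn\Xi_\turn+o(\kappa)$. Repeating it is a consistent Euler scheme for \eqref{eq:averaged} with step $q\kappa$, and such a scheme converges.
\end{proof}

\subsection{Admissible configurations}
\begin{definition}
A configuration $Y\in(\R^3)^K$ with $\sum M_iY_i=0$ and $\|Y\|=1$ is \emph{admissible} if it is not planar, if no three of its points are collinear, and if
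\begin{equation}\label{eq:admissible}
2M_jr_{ij}<\sum_{k}M_kr_{ik}\qquad\text{for all } i\ne j .
\end{equation}
\end{definition}

For $N=6$, an equilateral triangle of single bodies with the binary slightly above its centre is admissible. For larger $N$ more is true.

\begin{lemma}\label{lem:shapes}
If $N\ge7$, some connected component of the admissible set contains, for each site $i$, a configuration with $Y_i=0$.
\end{lemma}

\begin{proof}
Fix a closed equilateral triangle. Consider the configurations inside it with site $1$ at the centre and at least one single body at each vertex. Coincident points are allowed for the moment. Let $\varrho_1\ge\varrho_2\ge\varrho_3$ be the distances from site $i$ to the vertices. Ptolemy's inequality gives $\varrho_1\le\varrho_2+\varrho_3$, strictly if the site is at the centre. So the right side of \eqref{eq:admissible} is at least $2\varrho_1+2r_{i1}$, and it always exceeds $2\varrho_1$. Since $r_{ij}\le\varrho_1$ for all $j$ and $r_{i1}<\varrho_1$, the inequalities \eqref{eq:admissible} hold.

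There are at least four single bodies, so a spare one can replace the occupant of any vertex. Hence these configurations form a connected set. For each $i$, this set contains a configuration with three other bodies at the vertices and all remaining sites at the centre. Then site $i$ is at the centre of mass. A generic small perturbation preserving this property is non-planar and has no collinear triple. Finally, for $K\geq5$ the planar configurations and those with a collinear triple form an algebraic set of codimension at least two. Removing it does not disconnect a component of the open set \eqref{eq:admissible}.
\end{proof}

Let $\cH_X$ be the orthogonal complement of the infinitesimal rigid motions of $X$.

\begin{lemma}\label{lem:weights}
If $Y$ is admissible, the linear map $\alpha\mapsto\nabla\ell(Y)$ is an open map from the cone of weights to $\cH_Y$, and its image contains $Y$.
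\end{lemma}

\begin{proof}
For fixed $i$, the numbers $\alpha_{kij}$ are weights on the edges of a complete graph with $K-1\ge3$ vertices, and the $\alpha_{ij}$ are the weighted degrees. The map from edge weights to degrees is linear and onto. Positive edge weights give exactly the positive degree sequences in which each degree is less than the sum of the others. The gradients $\nabla r_{ij}$ span $\cH_Y$, because a complete framework spanning $\R^3$ is infinitesimally rigid. This proves openness. By \eqref{eq:admissible} we may take $\alpha_{ij}=M_iM_jr_{ij}/(2\sum M_k)$, and this choice gives $\nabla\ell(Y)=Y$.
\end{proof}

From now on $\cY$ is a connected, relatively open set of admissible configurations whose closure consists of admissible configurations.

\subsection{Self-similar states}
Given an eccentricity $e$, a \emph{self-similar state} is a reduced state
\[
\bu_*=(Y,Y,\eta,\sqrt2),\qquad Y\in\cY,
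\]
in which $\eta$ has semi-major axis $1/3$ and eccentricity $e$, and its plane is orthogonal to none of the vectors $d_{1k}+d_{1j}$, $k\neq j$. Such a state lies in $\cC$ and has $3w^2>2|h|$. Every turn is regular at it, apart from finitely many phases. The condition on the plane removes submanifolds of codimension two from $\cY\times SO(3)$, so the self-similar states form a connected set.

\begin{lemma}\label{lem:fuel}
If $e$ is close enough to $1$, then for every self-similar state $\bu_*$ the curve
\[
\lambda\mapsto D_{\rho(\lambda)}\bu_*,\qquad\rho(\lambda)=(1-\lambda)^{-1},\quad 0\le\lambda\le\tfrac12,
\]
is a regular solution of \eqref{eq:averaged}. The turns can be chosen so that along it the linear map from weights to $(V',\eta')\in\cH_X\times T_\eta\cE$ is open.
\end{lemma}

\begin{proof}
By scaling it suffices to treat $\lambda=0$. Let $\Delta\in T_\eta\cE$ generate the dilation of the ellipse about its focus. We need $X'=Y$, $V'=2Y$ and $\eta'=-4\Delta$. The equation for $w$ then follows from conservation of energy. By Lemma~\ref{lem:weights}, choose $\alpha_{kij}$ with $\nabla\ell=\sqrt2\,Y$. Then $\ell=\langle Y,\nabla\ell\rangle=\sqrt2$, and \eqref{eq:macro} gives the first two equations.

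It remains to distribute each $\alpha_{k1j}$ over finitely many signs and phases. Let $Z\subset T_\eta\cE$ be the convex set of values of $\eta'$ that can be obtained. The vectors $d_{1k}+d_{1j}$ span $\R^3$, and both signs are available. Hence $Z$ contains $B(\eta,\theta)b$ for all $\theta$ and all $|b|\le b_0$. By compactness of $\overline{\cY}$, the number $b_0>0$ can be taken independent of $Y$ and $\eta$.

The images of the maps $B(\eta,\theta)$ span $T_\eta\cE$. Indeed, a covector annihilating them is the differential of a local first integral $G$ of the Kepler problem with $\partial G/\partial\dot y=0$ along the ellipse. The Hamiltonian vector field of $G$ then solves the variational equation with $\delta y\equiv0$, so it vanishes, and so does $dG$. Thus $0$ is an interior point of $Z$.

Now use a Hohmann transfer. A tangential impulse $b$ at an apsis, where the speed is $v$, preserves the plane, the line of apsides and the distance of that apsis. It changes the distance of the opposite apsis by $2a^2vb$. The product of distance and speed at either apsis is $\sqrt{2a(1-e^2)}$. It follows that
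\[
\Delta=B(\eta,0)b_1+B(\eta,\pi)b_2,\qquad |b_1|=|b_2|=\sqrt{\frac{1-e^2}{8a}} .
\]
Choose $e$ so that $16|b_1|\le b_0$. Then $-8\Delta\in Z$, and therefore $-4\Delta$ is interior to $Z$. It is interior to a simplex in $Z$, whose vertices involve finitely many phases. This remains true after the phases are perturbed to regular ones, which proves both assertions.
\end{proof}

Fix such an $e$. Write $\bu\leadsto\tilde\bu$ if a regular solution of \eqref{eq:averaged} with piecewise continuous weights leads from $\bu$ to $gD_{2^m}\tilde\bu$, for some $g\in SO(3)$ and some integer $m\ge1$. The set of turns may change finitely often. By symmetry this relation is transitive.

\begin{proposition}\label{prop:transfer}
Each self-similar state $\bu_*$ has an open neighbourhood $\cN(\bu_*)$ in $\cC$ such that $\bu\leadsto\tilde\bu$ for all $\bu\in\cN(\bu_*)$ and $\tilde\bu\in\cN(\tilde\bu_*)$, for any two self-similar states $\bu_*$, $\tilde\bu_*$.
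\end{proposition}

\begin{proof}
By connectedness and transitivity it suffices to treat $\bu,\tilde\bu$ near the same $\bu_*$. To a reduced state associate the 2-jet $(X,V,w^2X/\|X\|^2)$. Add a small polynomial to $\rho(\lambda)Y$ to obtain a curve $\hat X$ on $[0,\frac12]$, with centre of mass zero, whose 2-jets at the ends are those of $\bu$ and $D_2\tilde\bu$.

Put $X=g(\lambda)\hat X$, where the rotations $g(\lambda)$ are determined by $g(0)=1$ and the requirement that $X$ has zero angular momentum. Their angular velocity in the moving frame is minus the inverse inertia tensor applied to the angular momentum of $\hat X$. It is $C^3$-small, and it vanishes together with its derivative at both ends. Hence $X$ is $C^3$-close to $\rho Y$, and its 2-jets at the ends are those of $\bu$ and $g(\frac12)D_2\tilde\bu$.

Set $V=X'$ and $w^2=\langle X,X''\rangle$. Choose a curve $\eta(\lambda)$ with the required end points, $C^1$-close to the self-similar one, and dilate it so that the energy vanishes. Since $X''\in\cH_X$, Lemma~\ref{lem:fuel} gives continuous weights producing the values $(X'',\eta')$. For these weights
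\[
w\ell=\langle X,w\nabla\ell\rangle=\langle X,X''\rangle=w^2,
\]
so the first equation of \eqref{eq:macro} holds as well. The equation for $w$ follows from conservation of energy.
\end{proof}

\subsection{Exact arrival}
The order of the visits is a discrete choice, and it can only give approximate control. Exact control comes from the phases. By the \emph{shape} of a configuration we mean its class under orientation-preserving similarities. A \emph{target} is a self-similar state $\bu_*$ over $Y\in\cY$ together with a map $\psi$ of one of two kinds:
\begin{enumerate}[(a)]
\item $Y_i=0$ and $\psi(X)=X_i$;
\item $\psi(X)$ gives the shape of $X$ in a chart centred at the shape of $Y$.
\end{enumerate}

\begin{lemma}\label{lem:arrival}
For each target there are $\beta>0$, a state $\bu^-\in\cN(\bu_*)$, and a programme whose phases depend continuously on a parameter $p$, $|p|\le2\beta$, with the following property. The solution starting at $\bu^-$ is regular and ends at a state $\bu(p)\in\cN(\bu_*)$ with $\psi(X)=p$.
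\end{lemma}

\begin{proof}
Let $\cH^0=\{A\in\cH_Y:\langle A,Y\rangle=0\}$ and $n=\dim\cH^0$. The differential $d\psi$ at $Y$ is surjective on $\cH^0$. This is clear in case (b). In case (a), the $i$-th components of the vectors $\nabla r_{ij}$ span $\R^3$, and subtracting multiples of $Y$ does not change them.

By Lemma~\ref{lem:weights}, the vectors $\nabla\ell/\ell$ at $Y$ fill an open subset of $Y+\cH^0$. Choose $n+1$ systems of rational weights, with regular turns, such that the successive differences $A_1,\dots,A_n$ of these vectors span $\cH^0$. Use them on consecutive blocks of length $\delta$ ending at $\lambda=0$, and solve \eqref{eq:averaged} backwards from $\bu_*$. For small $\delta$ the solution is regular and starts at some $\bu^-\in\cN(\bu_*)$.

Regard $w(\lambda)$ as a control in the closed system \eqref{eq:macro}. Let $\Pi_X(\lambda)$ and $\Pi_V(\lambda)$ be the derivatives of $\psi(X(0))$ with respect to $X(\lambda)$ and $V(\lambda)$. They are continuous in $\lambda$, and
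\[
\Pi_V(\lambda)=\Big(\int_\lambda^0\frac{\ell}{w}\Big)d\psi+O(\delta^2).
\]
A variation $\phi$ of $w$ changes $\psi(X(0))$ by $\int\phi\,\ell\,R\,d\lambda$, where
\[
R=-\Pi_XV/w^2+\Pi_V\nabla\ell/\ell .
\]
The first term is continuous. Up to positive factors, the jumps of $R$ between the blocks therefore tend to $d\psi(A_1),\dots,d\psi(A_n)$ as $\delta\to0$. So for small $\delta$ the values of $R$ span the range of $\psi$. Hence there are smooth functions $\phi_k$, supported inside the blocks, such that replacing $w$ by $w+\sum p_k\phi_k$ makes $p\mapsto\psi(X(0))$ a local diffeomorphism. We reparametrise so that it is the identity.

These variations of $w$ can be produced by the phase of a single turn $\turn$ at the binary. Indeed, the derivative of the $w$-component of \eqref{eq:averaged} with respect to this phase is $\alpha_\turn\sigma\,y\cdot n_\turn/(\omega|y|^3)\ne0$. So the equation for $w$ can be solved for the phase. Substituting the result into the equation for $\eta$ gives the required solution and phase function for small $p$.
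\end{proof}

Fix a compact set $\cK\subset\cY$, possibly empty. Given $\epsilon>0$, a \emph{task} is a condition on $X$ of one of two kinds:
\begin{enumerate}[(a)]
\item $X_i=\xi$, where $|\xi|\le\epsilon$ and $\cY$ contains a configuration with $Y_i=0$;
\item $X$ has the shape of a given element of $\cK$.
\end{enumerate}

\begin{proposition}\label{prop:stage}
There are constants $\epsilon$, $C_0$, a compact set $\cR$ as in Section~\ref{sec:excursion}, and compact sets of reduced states $\cO'\subset\operatorname{int}\cO$ with $\cO'\cap\cC\ne\emptyset$, such that the following holds for all small $\kappa$. Let $\bs$ be ready, with $\bu(\bs)\in\cO$ and $|\cI_0|\le\epsilon$. Then for any task there is a chain of ideal excursions from $\bs$ to a ready state that satisfies the task exactly and whose reduced state lies in $D_{2^m}\cO'$, with $1\le m\le C_0$. The chain has at most $C_0/\kappa$ excursions and a duration between $1/C_0$ and $C_0$. Its pairs $(\bu,\chi)$ lie in a compact subset of $\operatorname{int}\cR$ independent of $\kappa$.
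\end{proposition}

\begin{proof}
Choose a target of kind (a) for each site for which one exists. Choose a finite non-empty set of targets of kind (b) whose chart balls $|\psi|<\beta$ cover the shapes of $\cK$. The final states $\bu(p)$ of Lemma~\ref{lem:arrival} form a compact subset of the union of the corresponding sets $\cN(\bu_*)$. Take compact rotation-invariant neighbourhoods $\cO'\subset\operatorname{int}\cO$ of these final states, so small that each point of $\cO\cap\cC$ is a rotation of a point of that union.

Fix $\bu\in\cO\cap\cC$ and a target. By Proposition~\ref{prop:transfer}, $\bu\leadsto\bu^-$. Approximate the weights of this solution by piecewise constant rational ones, and append the programme of Lemma~\ref{lem:arrival}. Now apply Lemma~\ref{lem:average}. If the approximation is good enough and $\kappa$ is small, then from every ready state over a neighbourhood of $\bu$ we obtain chains, continuous in $p$, ending uniformly close to $gD_{2^m}\bu(p)$. After $gD_{2^m}$ is undone, the final reduced states lie in $\cO'$ and satisfy $|\psi(X)-p|\le\beta$ for $|p|\le2\beta$. By Brouwer's theorem, $\psi(X)$ takes every value in the ball of radius $\beta$. In case (a), the final position $X_i=2^mg\psi$ therefore takes every value in that ball too.

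Finitely many such neighbourhoods cover $\cO\cap\cC$. They also cover $\cO\cap\{|\cI_0|\le\epsilon\}$ if $\epsilon$ is small, and we take $\epsilon$ less than each $\beta$. Only finitely many programmes are used, all chosen before $\kappa$. This gives $C_0$ and $\cR$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{thm}\label{thm:dense}
Let $N\ge7$. For every sufficiently small $\mu>0$, the Newtonian $N$-body problem in $\R^3$ with masses $1,\dots,1,\mu$ has a collision-free solution $(q_1,\dots,q_N)$ on a bounded interval $[0,T)$ such that $q_k([0,T))$ is dense in $\R^3$ for every $k$. The distance between any two of its $N-2$ sites is comparable to $(T-t)^{-1}$.
\end{thm}

\begin{thm}\label{thm:shapes}
Let $N\ge6$ and let $\cK$ be a non-empty compact connected set of admissible configurations. For every sufficiently small $\mu>0$, the same problem has a solution with a non-collision singularity at a time $T$ such that the shape of its sites accumulates, as $t\to T$, on the shape of every element of $\cK$.
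\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:dense} and \ref{thm:shapes}]
For Theorem~\ref{thm:dense}, use Lemma~\ref{lem:shapes} to choose $\cY$ so that tasks of kind (a) exist for every site. For Theorem~\ref{thm:shapes}, choose $\cY\supset\cK$. Apply Proposition~\ref{prop:stage}, enlarge $\cR$ by its images under $D_{2^m}$ for $1\le m\le C_0$, and fix a small $\kappa$. Below, $C_\kappa$ denotes constants that may depend on $\kappa$ but not on the stage.

Let $\rho_0$ be large. Stage $n$ has a scale $\rho_n\ge2^n\rho_0$ and $L_n=\rho_n^5$. It is described in the units of length $\rho_n^{-4}$ and time $\rho_n^{-6}$, so the physical position of site $i$ is $\rho_nX_i$. The stage starts with a ready state $\bs_n$ satisfying
\begin{equation}\label{eq:induction}
\bu(\bs_n)\in\cO,\qquad|\cI_0(\bs_n)|\le\epsilon,
\end{equation}
a task, the chain provided for it by Proposition~\ref{prop:stage}, and an $L_n$-disc at $\bs_n$ and the first excursion of this chain. For $n=0$, take $\bu(\bs_0)\in\cO'\cap\cC$ and the constant disc.

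Apply Proposition~\ref{prop:shadow} to the excursions of the chain in turn. Their number is bounded and $F$ is Lipschitz. Hence the successive slow states stay within $C_\kappa L_n^{-1/2}$ of the ideal ones, and the pairs stay in $\cR_\kappa$. Let $\bs'$ be the last slow state, and set
\[
\rho_{n+1}=2^m\rho_n,\qquad\bs_{n+1}=D_{2^{-m}}\bs'.
\]
For large $\rho_0$, the state $\bs_{n+1}$ is ready and its reduced state lies in $\cO$.

The quantities \eqref{eq:integrals} are $O(\kappa)$ at $\bs_0$. During stage $n$ they change by at most $C_\kappa L_n^{-1/2}$, and the rescaling then divides them by at least $2$. So they remain bounded by $O(\kappa)+C_\kappa L_0^{-1/2}$. The same argument applies to the centre of mass, since a stage has duration at most $C_0$. As $\cI_\kappa-\cI_0=O(\kappa)$ on $\cO$, condition \eqref{eq:induction} persists, provided $\kappa$ was chosen small and $\rho_0$ large.

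Now choose the next task and its chain. Take the first excursion of that chain as $\chi'$ in the last application of Proposition~\ref{prop:shadow}. The resulting disc is within $O(L_n^{-1}\log L_n)$ of $\bs'$ and has Lipschitz constant $o(1)$. Under the bounded rescaling \eqref{eq:rescale} it therefore becomes an $L_{n+1}$-disc at $\bs_{n+1}$. This completes the induction.

We have an infinite sequence of compact discs, each mapped continuously into its predecessor by the backward flow. The inverse limit is non-empty, so one collision-free solution passes through all of them. In physical units, stage $n$ lasts a time comparable to $L_n\rho_n^{-6}=1/\rho_n$. Hence the total time $T$ is finite, and $T-t$ is comparable to $1/\rho_n$ during stage $n$. By Lemma~\ref{lem:flight} the distances between the sites are then comparable to $\rho_n$. In particular, $T$ is a non-collision singularity.

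The tasks were arbitrary. For Theorem~\ref{thm:dense}, choose sites $i_n$ and points $\xi_n\in\R^3$ with $|\xi_n|\le n$, such that $\{\xi_n:i_n=i\}$ is dense for each $i$. At stage $n$ impose $X_{i_n}=\xi_n/\rho_n$, which is a task when $\rho_0$ is large. At the end of the stage, site $i_n$ is within
\[
C_\kappa\rho_nL_n^{-1/2}=C_\kappa\rho_n^{-3/2}
\]
of $\xi_n$. So each site has a dense trajectory. Every stage ends at an encounter with the binary, when its two components and the messenger are within $C_\kappa\rho_n^{-4}$ of site $1$. Their trajectories are thus dense as well.

For Theorem~\ref{thm:shapes}, impose tasks of kind (b) along a sequence that accumulates on every point of $\cK$. The error in the shape at the end of stage $n$ is at most $C_\kappa L_n^{-1/2}$.
\end{proof}

\section{Concluding Remarks}

For $N\ge7$ it is impossible in general to assign to a singular solution an asymptotic line, an asymptotic plane, or even one escaping body. An approach to Simon's problem through asymptotic directions, as in \cite{Saari77,Quaschner}, must therefore be supplemented by an argument that covers the motions found here. Our construction uses only a tiny part of each disc at the next encounter. It neither proves nor suggests that singularities have positive measure.

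The proof uses the lightness of the messenger both to describe the encounters with the binary and to average. It uses five sites so that one of them can be at the centre of mass of a non-planar configuration. This leaves two questions.
\begin{enumerate}
\item Can every trajectory be dense when $N=5$ or $N=6$?
\item Does Theorem~\ref{thm:dense} hold for arbitrary positive masses?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Bolotin} S.~Bolotin, Degenerate billiards in celestial mechanics, arXiv:1612.08907.
\bibitem{BM} S.~V.~Bolotin and R.~S.~MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, \emph{Celestial Mech. Dynam. Astronom.} 77 (2000), 49--75.
\bibitem{DD} N.~Duignan and H.~R.~Dullin, On the $C^{8/3}$-regularisation of simultaneous binary collisions in the planar 4-body problem, arXiv:2103.13004.
\bibitem{Gerver84} J.~L.~Gerver, A possible model for a singularity without collisions in the five body problem, \emph{J. Differential Equations} 52 (1984), 76--90.
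\bibitem{Gerver91} J.~L.~Gerver, The existence of pseudocollisions in the plane, \emph{J. Differential Equations} 89 (1991), 1--68.
\bibitem{GHX} J.~Gerver, G.~Huang and J.~Xue, A new mechanism for noncollision singularities, preprint, 2022.
\bibitem{KQ} A.~Knauf and M.~Quaschner, Nondeterministic particle systems, arXiv:2411.04038.
\bibitem{MM} J.~N.~Mather and R.~McGehee, Solutions of the collinear four body problem which become unbounded in finite time, \emph{Lecture Notes in Physics} 38, Springer, 1975, 573--597.
\bibitem{McGehee} R.~McGehee, Triple collision in the collinear three-body problem, \emph{Invent. Math.} 27 (1974), 191--227.
\bibitem{Painleve} P.~Painlev\'e, \emph{Le\c{c}ons sur la th\'eorie analytique des \'equations diff\'erentielles}, Hermann, Paris, 1897.
\bibitem{Quaschner} M.~Quaschner, A general improbability result for non-collision singularities as subsystems with at most four particles, arXiv:2609.00876.
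\bibitem{Saari77} D.~G.~Saari, A global existence theorem for the four-body problem of Newtonian mechanics, \emph{J. Differential Equations} 26 (1977), 80--111.
\bibitem{SaariBook} D.~G.~Saari, \emph{Collisions, Rings, and Other Newtonian $N$-Body Problems}, CBMS Regional Conference Series in Mathematics 104, AMS, 2005.
\bibitem{Simon} B.~Simon, Fifteen problems in mathematical physics, in \emph{Perspectives in Mathematics}, Birkh\"auser, 1984, 423--454.
\bibitem{Xia} Z.~Xia, The existence of noncollision singularities in Newtonian systems, \emph{Ann. of Math.} 135 (1992), 411--468.
\bibitem{Xue} J.~Xue, Non-collision singularities in a planar 4-body problem, \emph{Acta Math.} 224 (2020), 253--388.
\bibitem{vonZeipel} H.~von Zeipel, Sur les singularit\'es du probl\`eme des $n$ corps, \emph{Ark. Mat. Astr. Fys.} 4 (1908), no.~32.
\end{thebibliography}

\appendix

\section{Proof of Proposition \ref{prop:binary}}\label{app:binary}

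We treat $\sigma=1$, the other sign being symmetric. All constants here are independent of $\kappa$. Introduce
\[
s=t/\kappa^3,\qquad\xi_\pm=(x-c_1\mp y/2)/\kappa^2,\qquad g_\pm=-\xi_\pm/|\xi_\pm|^3,
\]
so that $\xi_-=\xi_++y/\kappa^2$. Let a prime denote $d/ds$ and put $B^\theta=\partial\theta/\partial\dot y$. The 3-body problem becomes
\begin{equation}\label{eq:fast}
\begin{aligned}
\xi_+'&=W-\kappa(V_1+\dot y/2),& W'&=g_++g_-,& V_1'&=-\tfrac\kappa2(g_++g_-),\\
\eta'&=-\kappa B(g_+-g_-),&\theta'&=\kappa^3\omega-\kappa B^\theta(g_+-g_-).
\end{aligned}
\end{equation}
Take provisional parameters $(V_0,\eta_0,W_0,\nu,\theta_0)$, and let $w_0=|W_0|$. Let $\xi_K$ be the hyperbola of $\xi''=-\xi/|\xi|^3$ with pericentre at $s=0$ and asymptotic velocities $W_0$ and $w_0\nu$. Start \eqref{eq:fast} at $(\xi_K(0),\xi_K'(0),V_0,\eta_0,\theta_0)$. Consider
\[
\Lambda=\big(W,\ (V_1-V_0)/\kappa,\ (\eta-\eta_0)/\kappa\big).
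\]
On bounded $s$-intervals, the equations for $(\xi_+,\theta,\Lambda)$ are a regular perturbation in $\kappa$. So on such intervals, and in $C^1$ with respect to the parameters,
\begin{equation}\label{eq:limit}
\Lambda\to\big(\xi_K',\ -\tfrac12(\xi_K'-\xi_K'(0)),\ -B(\eta_0,\theta_0)(\xi_K'-\xi_K'(0))\big).
\end{equation}
We show that $\Lambda'$ and its parameter derivatives are $O((1+|s|)^{-2})$. It suffices to treat $s\ge0$.

Fix a small $\delta$ and then a large $s_1$. Suppose that on an interval starting at $s_1$ we have $|W-w_0\nu|\le\delta$ and $|\xi_+-sw_0\nu|\le2\delta s$, with $V_1,\eta$ within $\delta$ of their initial values. Then
\begin{equation}\label{eq:lower}
|\xi_+|\ge c(1+s),\qquad|\xi_-|\ge c(\kappa^{-2}+s).
\end{equation}
The second bound is clear when $\kappa^2s$ exceeds a large constant. Before that time $t=O(\kappa)$, so $y=y(0)+O(\kappa)$, while $\xi_+$ lies in a narrow cone about $\nu$, which is not parallel to $y(0)$. The bounds \eqref{eq:lower} give $|\Lambda'|\le C(1+s)^{-2}$. For $s_1$ large and $\kappa$ small this strictly improves the assumptions, which therefore hold for all $s\ge s_1$. This proves (i) and the existence of the limits.

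Let $\delta$ now denote a derivative with respect to a parameter, and put
\[
m=|\delta W|+|\delta V_1|+|\delta\eta|+\frac{|\delta\theta|}{1+t}+\frac{|\delta\xi_+|}{1+s},\qquad\bar m(s)=1+\int_0^s\frac{m(u)}{(1+u)^2}\,du .
\]
Then $|\delta y|+|\delta\dot y|+|\delta B|+|\delta B^\theta|\le C(1+t)m$, and $|\delta\xi_-|\le C(\kappa^{-2}+s)m$. By \eqref{eq:lower}, $|\delta g_\pm|\le C(1+s)^{-2}m$. For $t\ge1$ we have $|g_+-g_-|\le C\kappa^{-2}s^{-3}$, so $(1+t)|g_+-g_-|\le C(1+s)^{-2}$ for all $s$. Hence
\[
|\delta\Lambda'|\le C(1+s)^{-2}m,\qquad|\delta\theta'|\le C\kappa^3|\delta\eta|+C(1+s)^{-2}m .
\]
By integration, the first four terms of $m$ are at most $C\bar m$. It follows that $|\delta y(t)-\delta y(0)|\le Ct\bar m$, using the bound on $\delta\dot y$ for $t\le1$ and the bound on $\delta y$ for $t\ge1$. The identity
\[
\xi_+(s)=\xi_+(0)+\int_0^s(W-\kappa V_1)\,du-\frac{y(t)-y(0)}{2\kappa^2}
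\]
then gives $|\delta\xi_+|\le C(1+s)\bar m$. So $m\le C\bar m$, and $m$ is bounded by Gronwall's inequality.

Consequently \eqref{eq:limit} holds in $C^1$ also at $s=\pm\infty$. In particular, the incoming values of $(V_1,\eta,W)$ converge in $C^1$ to $(V_0,\eta_0,W_0)$. By the inverse function theorem they can replace the latter as parameters. This gives (ii), the formula for $V_1^+$ being conservation of momentum. It also gives the limits of $W^+$ and $(\eta^+-\eta)/\kappa$. The last limit in \eqref{eq:gain} follows from $dh(Bb)=\dot y\cdot b/2$ and the equality of $\frac12|W|^2+|V_1|^2+h$ at $t=\pm\infty$. Each step of the construction commutes with scaling. \qed

\section{Proof of Lemma \ref{lem:flight}}\label{app:flight}

Here $\kappa$ is fixed, and $t$ denotes unscaled time. We treat $0\le t\le CL$, negative times being symmetric. We use the following form of Gronwall's inequality. Suppose that
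\begin{equation}\label{eq:gronwall}
|\dot\pi|\le\varphi,\qquad|\dot\xi|\le C|\pi|+\varphi,\qquad\varphi=C(1+t)^{-3}(|\xi|+|\pi|)+CL^{-2}.
\end{equation}
Then $m=|\pi|+|\xi|/(1+t)$ satisfies $m(t)\le C\big(m(0)+L^{-1}+\int_0^t(1+u)^{-2}m\,du\big)$. Hence
\begin{equation}\label{eq:gronwall2}
m(t)\le C\big(m(0)+L^{-1}\big).
\end{equation}

Write the $N$-body equations as $(\dot Q,\dot P)=(f(P),0)+g_{\rm near}+g_{\rm far}$. The term $g_{\rm near}$ comes from the interaction of the messenger with site $i$, and $g_{\rm far}$ from all other interactions outside the binary. Let $(\bar Q,\bar P)$ be the solution starting at $\iota_L(\bz)$ with $g_{\rm far}$ omitted. This is the isolated encounter together with the free motion of the other sites. In the tube $|P-\bar P|+|Q-\bar Q|/(1+t)\le c$, for small $c$, we have
\[
|g_{\rm near}|\le C(1+t)^{-2},\qquad|Dg_{\rm near}|\le C(1+t)^{-3}.
\]
For the $(\eta,\theta)$ components, this uses that the binary responds only to the difference of the forces on its two bodies. In particular,
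\[
\bar P=P^++O\big((1+t)^{-1}\big),\qquad\bar Q=LQ_0+tf(P^+)+O(\log(2+t)).
\]
Since the flight is clear, in the same tube $|g_{\rm far}|\le CL^{-2}$ and $|Dg_{\rm far}|\le CL^{-3}$.

As long as the solution stays in the tube, $(Q-\bar Q,P-\bar P)$ satisfies \eqref{eq:gronwall} with zero initial value. By \eqref{eq:gronwall2} it never leaves the tube, and $P-\bar P=O(1/L)$ and $Q-\bar Q=O(1)$. This proves the $C^0$ statements.

Let $\delta$ be a derivative with respect to a component of $\bz$, and put $\xi=\delta Q-L\,\delta Q_0$ and $\pi=\delta P$. Both are bounded at $t=0$. The vector $\delta Q_0$ translates the messenger and site $i$ together, and it has no $\theta$ component when $i=1$. Thus $Dg_{\rm near}\,\delta Q_0=0$, while $Dg_{\rm far}\,L\,\delta Q_0=O(L^{-2})$. So $(\xi,\pi)$ satisfies \eqref{eq:gronwall}. Hence $m$ is bounded and $|\dot\pi|\le C(1+t)^{-2}$.

The same bound holds for $\bar\pi=\delta\bar P$ for all $t\geq0$, so $\bar\pi(t)\to\delta P^+$. On bounded time intervals, $\pi-\bar\pi\to0$ as $L\to\infty$. Together these facts give
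\[
|\pi(t)-\delta P^+|\le C(1+t)^{-1}+o(1),
\]
uniformly in $t$. Integrating the equation for $\xi$ gives $\xi(t)=tDf(P^+)\,\delta P^++o(L)$. This is the convergence of the $\bz$-derivatives of $\Phi_L$. Its time derivative is $(\dot Q,L\dot P)=(f(P^+),0)+O(1/L)$, which completes the proof. \qed

\end{document}
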